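\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Pp{\mathbb{P}}
\newcommand\T{\mathcal{T}}
\newcommand\GG{\mathbf{G}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Local limit theorems of arbitrary genus]{Local limit theorems of arbitrary genus for random walks on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a symmetric, finitely supported and aperiodic random walk on a non-elementary torsion-free hyperbolic group, with return probabilities $p_n(e)\sim C\rho^nn^{-3/2}$. We prove that its $n$th step has commutator length $g$ with probability asymptotic to $C^{1-2g}\rho^nn^{3g-3/2}/(g!\,(48\pi)^g)$. More generally, we compute the asymptotic probability that $k$ independent walks cobound a surface of least genus $g$. The answer depends on the group and on the walk only through $C$ and $\rho$, and its coefficients are the intersection numbers of $\psi$-classes on the moduli space of curves.
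\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group and let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. Write $X_n$ for the product of $n$ independent elements of law $\mu$ and $p_n(x)=\Pp(X_n=x)$. We assume that the walk is \emph{aperiodic}, i.e.\ $p_n(e)>0$ for large $n$. After the work of Lalley \cite{Lalley} on free groups and of Gou\"ezel and Lalley \cite{GL} on cocompact Fuchsian groups, Gou\"ezel \cite{Gouezel} proved the local limit theorem
\begin{equation}\label{eq:LLT}
p_n(e)\sim C_\mu\,\rho^n n^{-3/2},
\end{equation}
where $C_\mu>0$ and $\rho<1$ is the spectral radius.

In a space with fundamental group $\Gamma$, this is the probability that the loop $X_n$ bounds a disc. We are interested in the probability that it bounds a surface of higher genus. The \emph{commutator length} $\cl(x)$ is the least number of commutators whose product is $x$. It has the following version for several loops.

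\begin{definition}
The \emph{genus} $\gen(x_1,\dots,x_k)$ of a tuple of elements of a group is the least $g\geq0$ such that some product $t_1x_1t_1^{-1}\cdots t_kx_kt_k^{-1}$ is a product of $g$ commutators. It is infinite if there is no such $g$.
\end{definition}

Thus $\gen(x)=\cl(x)$, and $\gen(x,y)=0$ if and only if $x$ is conjugate to $y^{-1}$.

Calegari and Maher \cite{CM} showed that a homologically trivial random walk typically has stable commutator length of order $n/\log n$, so that bounded genus is a rare event. The corresponding counting problem has been solved by Park \cite{Park} for commutators in free groups, and by Erlandsson and Souto \cite{ES} in every genus for closed hyperbolic surfaces. For random walks, the exact size of this event does not seem to be known beyond isotropic walks on free groups, where it reduces to counting. This is the case even for the probability that $X_n$ is a commutator. We solve this problem for all $g$ and $k$.

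\subsection{Main results}
The assumptions above are in force in all our statements.

\begin{theorem}\label{thm:one}
For every $g\geq0$, as $n\to+\infty$,
$$\Pp\big(\cl(X_n)=g\big)\sim \frac{C_\mu^{\,1-2g}}{g!\,(48\pi)^g}\;\rho^n\,n^{3g-3/2}.$$
\end{theorem}

For $2g-2+k>0$, let $\langle\tau_{d_1}\cdots\tau_{d_k}\rangle_g$ be the integral of $\psi_1^{d_1}\cdots\psi_k^{d_k}$ over the moduli space $\overline{\mathcal M}_{g,k}$ of stable curves, and set
$$P_{g,k}(t)=\sum_{d_1+\dots+d_k=3g-3+k}\langle\tau_{d_1}\cdots\tau_{d_k}\rangle_g\;t_1^{d_1}\cdots t_k^{d_k}.$$
We use the customary conventions $P_{0,1}(t)=t^{-2}$ and $P_{0,2}(t)=(t_1+t_2)^{-1}$. We also set
$$\beta=2\sqrt\pi\,C_\mu .$$
Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $g\geq0$ and $k\geq1$, and let $X^1,\dots,X^k$ be independent $\mu$-random walks. If $n_1,\dots,n_k$ tend to infinity and the ratios $n_i/n_j$ stay bounded, then
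$$\Pp\big(\gen(X^1_{n_1},\dots,X^k_{n_k})=g\big)\sim
2^{g-1}\beta^{\,2-2g-k}\;P_{g,k}(n_1,\dots,n_k)\prod_{j=1}^k\rho^{n_j}\sqrt{\frac{n_j}{\pi}} .$$
\end{theorem}

The case $(g,k)=(0,1)$ is \eqref{eq:LLT}, which we use in the proof. Theorem~\ref{thm:one} is the case $k=1$, because $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$, see \cite{IZ}.

The constant $C_\mu$ is not explicit in general, but it only enters through its power $2-2g-k$, the Euler characteristic of the surface. This produces limits which depend neither on $\Gamma$ nor on $\mu$.

\begin{corollary}\label{cor:universal}
Let $X$ and $Y$ be independent $\mu$-random walks. Then
$$\Pp(X_n=e)\;\Pp(X_n\text{ is a commutator})\sim\frac{\rho^{2n}}{48\pi},\qquad
\Pp(X_n\text{ is conjugate to }Y_n)\sim\frac{\rho^{2n}}{4\pi}.$$
\end{corollary}

\subsection{Counting geodesics and counting maps}
Our results should be compared with two enumeration problems, from which we borrow ideas.

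The first is the count of closed geodesics of commutator length $g$ on a closed hyperbolic surface $\Sigma$. Erlandsson and Souto \cite{ES} show that the number of those with length at most $L$ is asymptotic to a constant times $L^{6g-4}\exp(L/2)$. They parametrize most of them by trivalent graphs drawn in $\Sigma$, and we follow this strategy. It goes back to the description of products of commutators in free groups by Wicks \cite{Wicks} and Culler \cite{Culler}. Descriptions of this type in hyperbolic groups are due to Olshanskii \cite{Olshanskii} and to Grigorchuk and Lysionok \cite{GrL}. We prove the version that we need in Proposition~\ref{prop:wicks}.

The second is the count of gluings of $k$ large polygons into a surface of genus $g$. Okounkov \cite{Okounkov} related its asymptotics to intersection numbers, by erasing the trees attached to a map and applying Kontsevich's formula \cite{Kontsevich}. Informally, this is the case of a free group of infinite rank in Theorem~\ref{thm:main}.

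For a general walk there are neither explicit transition probabilities nor trees to erase. The table shows what replaces them. Here $R=1/\rho$ and $G_r$ is the Green function.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
{\bf Ribbon graph} & {\bf Random walk}\\ \hline
face with variable $\lambda_j$ & walk with parameter $r_j=R\exp(-\lambda_j^2)$\\ \hline
edge with weight $1/(\lambda_i+\lambda_j)$ & $\sum_xG_{r_i}(x)G_{r_j}(x)\sim\beta/(\lambda_i+\lambda_j)$\\ \hline
trivalent vertex & integral over $(\partial\Gamma)^3$, equal to $\beta^{-2}$\\ \hline
\end{tabular}
\end{center}

\subsection{Organization of the paper}
Section~\ref{sec:basics} collects the facts on hyperbolic groups and Green functions that we use.

In Section~\ref{sec:graphs}, we show that every tuple of genus at most $g$ can be read, almost without cancellation, on a labelled ribbon graph. For generic labels, this graph is essentially unique.

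In Section~\ref{sec:real}, we compute the asymptotics of the sum of the Green function over these tuples, for real parameters.

In Section~\ref{sec:complex}, we bound the Green function at complex parameters by means of loop erasure. This bound replaces the monotonicity argument of \cite{GL}, which does not apply to our sums.

In Section~\ref{sec:proof}, we deduce Theorem~\ref{thm:main} by Fourier inversion.

\section{Random walks on hyperbolic groups}\label{sec:basics}

{\bf Standing assumptions.} We fix $(g,k)\neq(0,1)$. The word length $|\cdot|$ and the distance $d$ are those defined by the support $S$ of $\mu$, and $B_n$ is the ball of radius $n$. We write $(x|y)_z$ for the Gromov product, $(x|y)=(x|y)_e$, and $\overline\Gamma=\Gamma\cup\partial\Gamma$. We choose a geodesic $[e,x]$ for every $x$. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Hyperbolic geometry}
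We refer to \cite{BH} for the following standard facts. Say that a product $y_1\cdots y_m$ is \emph{$C$-straight} if $\sum|y_i|\leq|y_1\cdots y_m|+C$. Its partial products then lie within a bounded distance of $[e,y_1\cdots y_m]$. They appear along it in the right order when the $y_i$ are long.

\begin{lemma}\label{lem:chain}
For all $D$ and $m$, there exist $L$ and $C$ such that the following holds. If $|y_i|\geq L$ and $(y_i^{-1}|y_{i+1})\leq D$ for all $i$, then $y_1\cdots y_m$ is $C$-straight.
\end{lemma}

Centralizers of non-trivial elements are infinite cyclic, and translation lengths of non-trivial elements are bounded away from zero. Hence, for $s\neq e$ and any $s'$,
\begin{equation}\label{eq:centralizer}
\#\{u\in B_n\;:\;u^{-1}su=s'\}\leq C(n+1),
\end{equation}
with $C$ independent of $s$ and $s'$.

Let $\Omega\subset\overline\Gamma^{\,3}$ be the open set of triples in which no boundary point is repeated. Each such triple has a center, well defined up to a bounded error, so the action of $\Gamma$ on $\Omega$ is proper and cocompact. We can therefore fix a continuous symmetric function $\varphi\geq0$, with compact support in $\Omega$, such that
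\begin{equation}\label{eq:unity}
\sum_{\gamma\in\Gamma}\varphi(\gamma x,\gamma y,\gamma z)=1\qquad\text{on }\Omega.
\end{equation}
We extend it by zero to $\overline\Gamma^{\,3}$. Pairwise Gromov products are bounded on its support.

\subsection{Green function and Ancona inequalities}
For $|z|\leq R$, set $G_z(x)=\sum_np_n(x)z^n$ and $G_z(x,y)=G_z(x^{-1}y)$. Symmetry and the Cauchy--Schwarz inequality give $p_n(x)\leq p_{2\lfloor n/2\rfloor}(e)$. By \eqref{eq:LLT},
\begin{equation}\label{eq:uniform}
R^np_n(x)\leq C(1+n)^{-3/2}\qquad\text{for all }x\text{ and }n.
\end{equation}
In particular the series converge on the closed disc. We rely on the following results, see \cite[Theorem~2.3, Lemma~2.5, Theorem~2.9]{Gouezel}.

\begin{theorem}[Gou\"ezel]\label{thm:ancona}
The following hold, uniformly in $r\in[1,R]$.
\begin{enumerate}
\item For every $D$, there exists $C$ such that, whenever $(x|z)_y\leq D$,
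$$C^{-1}G_r(x,y)G_r(y,z)\leq G_r(x,z)\leq CG_r(x,y)G_r(y,z).$$
\item For all $n$, we have $\sum_{|x|=n}G_R(x)^2\leq C$.
\item Assume that $d(x,y)+d(x',y')$ and $d(x,y')+d(x',y)$ both exceed $d(x,x')+d(y,y')+2n$, with $n$ large. Then
$$\left|\frac{G_r(x,y)G_r(x',y')}{G_r(x,y')G_r(x',y)}-1\right|\leq C\exp(-cn).$$
\end{enumerate}
\end{theorem}

The condition in (3) says that, in an approximating tree, a segment of length about $n$ separates $x,x'$ from $y,y'$. By (1), $G_r$ is multiplicative up to a constant along straight products of boundedly many factors. By \eqref{eq:uniform}, $G_R(x)$ tends to $0$ as $|x|\to\infty$, and (1) improves this to
\begin{equation}\label{eq:decay}
G_R(x)\leq C\exp(-c|x|).
\end{equation}

Define the Na\"im kernel by
$$\theta_r(x,y)=\frac{G_r(x,y)}{G_r(x)G_r(y)}.$$

\begin{lemma}\label{lem:naim}
The map $(r,x,y)\mapsto\theta_r(x,y)$ extends to a positive continuous function of $r\in[1,R]$ and of $(x,y)\in\overline\Gamma^{\,2}$ outside the diagonal of $\partial\Gamma$. Moreover, fix $D$ and $m$, and assume that $(y_i^{-1}|y_{i+1})\leq D$ for all $i$. As $\min|y_i|\to\infty$, uniformly in $r\in[1,R]$,
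\begin{equation}\label{eq:factor}
G_r(y_1\cdots y_m)=(1+o(1))\prod_{i=1}^mG_r(y_i)\prod_{i=1}^{m-1}\theta_r(y_i^{-1},y_{i+1}).
\end{equation}
\end{lemma}

\begin{proof}
When $(x|y)$ and $(x'|y)$ are bounded, $\theta_r(x,y)$ is bounded above and below by Theorem~\ref{thm:ancona}(1). By Theorem~\ref{thm:ancona}(3) with $y'=e$, the ratio $\theta_r(x,y)/\theta_r(x',y)$ tends to $1$ as $(x|x')\to\infty$, uniformly in $r$. The kernel is symmetric, and it is continuous in $r$ for fixed $x,y\in\Gamma$. This proves the first claim.

Set $q_i=y_1\cdots y_i$. By Lemma~\ref{lem:chain}, we can apply Theorem~\ref{thm:ancona}(3) to the pairs $(e,q_{i-1})$ and $(q_i,q_{i+1})$. We get
$$\frac{G_r(q_{i+1})}{G_r(q_i)}=(1+o(1))\frac{G_r(y_iy_{i+1})}{G_r(y_i)}=(1+o(1))\,\theta_r(y_i^{-1},y_{i+1})\,G_r(y_{i+1}).$$
Multiplying over $i$ gives \eqref{eq:factor}.
\end{proof}

Finally, we introduce
$$I(r,r')=\sum_xG_r(x)G_{r'}(x),\qquad J(r)=\sum_{x,y}G_r(e,x)G_r(x,y)G_r(y,e).$$
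We have $I(r,r')=\sum_{m,n}p_{m+n}(e)r^m(r')^n$ and $J(r)=\sum_n\binom{n+2}{2}p_n(e)r^n$. Fix $\zeta,\zeta'>0$, and take $r=R\exp(-\zeta/N)$ and $r'=R\exp(-\zeta'/N)$. Comparing these sums with integrals by means of \eqref{eq:LLT}, we find, as $N\to\infty$,
\begin{equation}\label{eq:IJ}
I(r,r')\sim\frac{\beta\sqrt N}{\sqrt\zeta+\sqrt{\zeta'}},\qquad
J(r)\sim\frac\beta8\Big(\frac N\zeta\Big)^{3/2}.
\end{equation}

\section{Tuples of bounded genus and ribbon graphs}\label{sec:graphs}

\subsection{Labelled ribbon graphs}
Let $\T$ be the finite set of isomorphism classes of connected oriented ribbon graphs of genus $g$, with faces numbered from $1$ to $k$, such that each face contains exactly one leaf and all other vertices are trivalent. By Euler's formula, the numbers of edges and of trivalent vertices are
$$E=6g-6+5k,\qquad V=4g-4+3k.$$
We denote by $\bar h$ the reverse of an oriented edge $h$. We read each face as a closed path starting at its leaf. Every oriented edge $h$ then occurs exactly once, in a face whose number we denote by $j(h)$.

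A \emph{labelling} of $T\in\T$ assigns to each oriented edge an element $a(h)$ of a group, with $a(\bar h)=a(h)^{-1}$. Let $w_j(a)$ be the product of the labels along the $j$th face, and $w(a)=(w_1(a),\dots,w_k(a))$. Thickening $T$ to a surface shows that $\gen w(a)\leq g$.

A labelling in $\Gamma$ is \emph{$D$-taut} if, at each trivalent vertex, the labels of the three outgoing edges have pairwise Gromov products at most $D$.

\begin{proposition}\label{prop:wicks}
There exists $D_0$ such that every $x\in\Gamma^k$ of genus at most $g$ equals $w(a)$ for some labelling $a$ of some $T\in\T$ in which each product $w_j(a)$ is $D_0$-straight. In particular, $a$ is $D_0$-taut.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to words.}
Let $F$ be the free group on $S$. The tuple $x$ has a lift to $F^k$ of genus at most $g$. Indeed, one lifts all the terms of the defining equation except $x_k$, and solves for the latter. Choose such a lift of minimal total length.

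By Culler's argument \cite{Culler}, this lift is, letter for letter, of the form $w(A)$, where $A$ labels some $T\in\T$ by possibly empty words. Let us recall why. Map a surface of genus $g$ to a rose so that its $k$ boundary components spell the $k$ reduced words, starting from marked points. The preimages of the midpoints of the petals contain disjoint arcs which pair up the letters. As the words are reduced, none of these arcs cuts off a disc without marked point. Group them into parallel classes and complete these to a maximal system of such arcs. The dual graph belongs to $\T$. We label each of its edges by the word read across the corresponding class.

Let $a$ be the image of $A$ in $\Gamma$. By minimality, every $A(h)$ is a geodesic word. We claim that $\sum_h|a(h)|-\sum_j|x_j|$ is bounded independently of $x$, which proves the proposition.

\emph{Step 2. A long cancellation.}
Assume that this quantity tends to infinity along a sequence of tuples. After extraction, $T$ is fixed and each word $A(h)$ is either constant or of length tending to infinity. Call $h$ \emph{growing} in the second case.

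By Lemma~\ref{lem:chain} and a further extraction, some face contains two consecutive growing edges $f$ and $h$, separated by a constant word $b$, such that
$$\big(a(f)^{-1}\,\big|\,b\,a(h)\big)\to+\infty.$$
Fix an integer $t$, large in terms of $|b|$. For $i\leq t$, let $u_i$ be the prefix of length $i$ of $A(\bar f)$. Far enough in the sequence, every $u_i$ is within $C_0$ of $[e,b\,a(h)]$, where $C_0$ only depends on the hyperbolicity constant.

\emph{Step 3. Shortening.}
Suppose first that $h\neq\bar f$. Let $v$ be a geodesic word for $u_t^{-1}b\,a(h)$, so that $|v|\leq|a(h)|+|b|-t+2C_0$. Replace $A(h)$ by $b^{-1}u_tv$ and $A(\bar h)$ by its inverse. This does not change $a$, and it increases the total length by at most $4|b|+4C_0$. But the face now contains the subword $u_t^{-1}bb^{-1}u_t$, whose cancellation saves $2t+2|b|$ letters. This contradicts minimality.

Suppose now that $h=\bar f$. The only occurrences of this edge are then in the subword $A(h)^{-1}bA(h)$. The $u_i$ are prefixes of $A(h)$ and lie close to $[e,b\,a(h)]$. Hence $|u_i^{-1}bu_i|$ is bounded in terms of $|b|$ for $i\leq t$. As $t$ is large, two of these elements are equal in $\Gamma$, say for $i<i'$. Replacing the prefix $u_{i'}$ of $A(h)$ by $u_i$ gives a shorter lift of $x$ of genus at most $g$. This is again a contradiction.
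\end{proof}

We fix $D\geq D_0$ which also bounds the Gromov products on the support of $\varphi$. For a labelling $a$, we set
$$\Phi(a)=\prod_v\varphi\big(a(h_1),a(h_2),a(h_3)\big),$$
where $v$ runs over the trivalent vertices and $h_1,h_2,h_3$ are the edges leaving $v$. If $\Phi(a)>0$, then $a$ is $D$-taut.

\subsection{Generic labellings}
Until the end of Section~\ref{sec:real}, we fix $\zeta\in(0,+\infty)^k$ and let $N$ tend to infinity. We set $r_j=R\exp(-\zeta_j/N)$ and
$$\GG(x)=\prod_{j=1}^kG_{r_j}(x_j),\qquad H(a)=\prod_hG_{r_{j(h)}}(a(h)),$$
where the second product is over all oriented edges. The total weight of the labellings of $T$ is
\begin{equation}\label{eq:ZT}
Z_T=\sum_aH(a)=\prod_{\{h,\bar h\}}I(r_{j(h)},r_{j(\bar h)}).
\end{equation}
By \eqref{eq:IJ}, it has order $N^{E/2}$. Under the probability measure $H/Z_T$, the labels of distinct edges are independent.

Choose a positive orientation of each edge. Set $\ell=\lceil N^{1/8}\rceil$ and let $K$ be a constant, to be chosen in Proposition~\ref{prop:rigid}.

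\begin{definition}
A labelling $a$ is \emph{long} if $|a(h)|\geq N^{1/4}/2$ for all $h$. It is \emph{generic} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] $|a(h)|\geq N^{1/4}$ for all $h$.
\item[(G2)] Let $h,f$ be positive edges, let $p,q\in[e,a(h)]$ satisfy $d(p,q)\geq\ell$, and let $\gamma\in\Gamma$. If $\gamma p$ and $\gamma q$ are within $K$ of $[e,a(f)]$, then $f=h$ and $\gamma=e$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:generic}
For every $K$, the non-generic labellings have total weight $o(N^{E/2})$.
\end{lemma}

\begin{proof}
We have $G_r(x)\leq(r/R)^{|x|}G_R(x)$. By Theorem~\ref{thm:ancona}(2) and \eqref{eq:IJ}, a given label has length $m$ with probability at most $CN^{-1/2}\exp(-cm/N)$. We may therefore assume that all the lengths lie between $N^{1/4}$ and $N^2$.

Suppose that (G2) fails. By thinness of quadrilaterals, all of $\gamma[p,q]$ is within a constant $K'$ of $[e,a(f)]$, and we may assume that $d(p,q)=\ell$. Let $\eta>0$ be small. We claim that one of the following holds.
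\begin{enumerate}
\item[(a)] The geodesics of the positive edges contain two non-overlapping segments, which represent elements $u$ and $u'\in B_{K'}uB_{K'}$ when suitably oriented, with $|u|\geq\eta\ell/5$.
\item[(b)] They contain a segment representing an element $u$ of length $\ell$ such that $u^{-1}su\in B_{\eta\ell}$ for some $s\in B_{\eta\ell}\setminus\{e\}$.
\end{enumerate}
If $f\neq h$, then (a) holds. Assume that $f=h$, so that $\gamma\neq e$. If $\gamma$ moves both $p$ and $q$ by at most $\eta\ell$, then (b) holds with $u=p^{-1}q$ and $s=p^{-1}\gamma p$. If it moves one of them by more, then (a) holds for the subsegment of $[p,q]$ of length $\lfloor\eta\ell/4\rfloor$ issued from this point.

Cut the labels at the ends of these segments and apply Theorem~\ref{thm:ancona}(1). The weight $H(a)$ is at most a constant times the product of $G_R^2$ over the pieces. Summing over one unconstrained piece costs at most $CN^2$.

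In case (a), there are boundedly many $u'$ for each $u$. By \eqref{eq:decay}, the total weight is at most $N^C\exp(-c\eta\ell)$. In case (b), there are at most $C\ell\,|B_{\eta\ell}|^2$ choices of $u$ by \eqref{eq:centralizer}. The total weight is thus at most $N^C|B_{\eta\ell}|^2\exp(-c\ell)$. Both bounds tend to $0$ if $\eta$ is small enough.
\end{proof}

\subsection{Uniqueness of the graph}
Let $\sigma$ be a map from the vertices of $T$ to $\Gamma$ which equals $e$ at the leaves. For an edge $h$ going from $v$ to $v'$, set $a^\sigma(h)=\sigma(v)^{-1}a(h)\sigma(v')$. Then $w(a^\sigma)=w(a)$. Since $T$ is connected, distinct maps $\sigma$ give distinct labellings.

\begin{proposition}\label{prop:rigid}
There exist $K$ and $C$ such that the following holds for large $N$. Let $a$ be a generic $D$-taut labelling of $T$ and let $a'$ be a long $D$-taut labelling of $T'$. If $w(a')=w(a)$, then $T'=T$ and $a'=a^\sigma$ with $\max_v|\sigma(v)|\leq C$.
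\end{proposition}

\begin{proof}
In this proof, ``close'' means within a distance bounded in terms of $D$, $g$, $k$ and the hyperbolicity constant. We take $K$ larger than the finitely many such bounds that occur.

Write $x=w(a)$ and $\Lambda_j=[e,x_j]$. For an oriented edge $h$ of $T$, let $h^-$ and $h^+=h^-a(h)$ be the partial products of $w_{j(h)}(a)$ just before and just after $h$. By Lemma~\ref{lem:chain}, each $\Lambda_j$ is a union of consecutive segments $\Lambda_h$, one for each edge of the $j$th face, and the ends of $\Lambda_h$ are close to $h^\pm$. The element $\gamma_h=\bar h^+(h^-)^{-1}$ satisfies
\begin{equation}\label{eq:pairing}
\gamma_hh^-=\bar h^+,\qquad\gamma_hh^+=\bar h^-.
\end{equation}
We define $\Lambda'_{h'}$ and $\gamma'_{h'}$ for $a'$ in the same way.

We first observe that $\gamma_h$ determines $\Lambda_h$. The geodesics $\Lambda_{j(h)}$ and $\gamma_h^{-1}\Lambda_{j(\bar h)}$ are close to each other along $\Lambda_h$. If $h$ ends at a leaf, both stop at $h^+$. Otherwise, let $\bar h,h_2,h_3$ be the edges leaving the end of $h$, in cyclic order. Then the first geodesic continues towards $h^+a(h_2)$ and the second towards $h^+a(h_3)$. By tautness, they diverge near $h^+$. The same holds at $h^-$. Therefore, up to a bounded error at its ends, $\Lambda_h$ is the set of points of $\Lambda_{j(h)}$ which $\gamma_h$ sends close to $\Lambda_{j(\bar h)}$. This also applies to $a'$.

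Now let $h'$ be an oriented edge of $T'$. The element $\gamma'_{h'}$ sends $\Lambda'_{h'}$ close to $\Lambda'_{\bar h'}$. There are only $2E$ segments $\Lambda_h$. Hence $\Lambda'_{h'}$ has a subsegment of length at least $cN^{1/4}$ which lies in some $\Lambda_h$ and is sent close to some $\Lambda_f$, with $j(h)=j(h')$ and $j(f)=j(\bar h')$.

By (G2), either $f=h$ and $\gamma'_{h'}=e$, or $f=\bar h$ and $\gamma'_{h'}=\gamma_h$. In the first case, $\Lambda'_{h'}$ and $\Lambda'_{\bar h'}$ would be long non-overlapping segments of the same geodesic and close to each other, which is impossible. We are thus in the second case. By the previous observation, $\Lambda'_{h'}$ and $\Lambda_h$ coincide up to a bounded error, and so do $\Lambda'_{\bar h'}$ and $\Lambda_{\bar h}$.

All these segments are long. So $h'\mapsto h$ is a bijection which preserves the faces, the order along each face and the reversal of edges. It identifies $T'$ with $T$.

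Each partial product for $a'$ is now obtained from the corresponding one for $a$ by right multiplication by a bounded element. The two labellings satisfy \eqref{eq:pairing} with the same $\gamma_h$. Hence this bounded element is the same for the three corners at a given vertex, and it is trivial at the leaves. This defines $\sigma$.
\end{proof}

Let $\mathcal G_N$ be the set of tuples $w(a)$, where $a$ is generic and $D$-taut. For $x\in\Gamma^k$, let $M_N(x)$ be the sum of $\Phi(a)$ over all $T\in\T$ and all long labellings $a$ of $T$ with $w(a)=x$.

\begin{corollary}\label{cor:mult}
As $N\to\infty$, $M_N(x)$ tends to $1$ uniformly in $x\in\mathcal G_N$.
\end{corollary}

\begin{proof}
Write $x=w(a)$ with $a$ generic and $D$-taut. By Proposition~\ref{prop:rigid}, $M_N(x)$ is the sum of $\Phi(a^\sigma)$ over the maps $\sigma$ with values in a fixed ball $B_C$. All these labellings are long by (G1). By properness, we may enlarge $C$ so that only elements of $B_C$ contribute to \eqref{eq:unity} for triples with Gromov products at most $D$.

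Right multiplication by an element of $B_C$ moves a long element by $o(1)$ in $\overline\Gamma$, and $\varphi$ is uniformly continuous. Hence
$$M_N(x)=\prod_v\sum_{\gamma\in B_C}\varphi\big(\gamma^{-1}a(h_1),\gamma^{-1}a(h_2),\gamma^{-1}a(h_3)\big)+o(1)=1+o(1).\qedhere$$
\end{proof}

\section{Asymptotics of the Green function of genus $g$}\label{sec:real}

For $|z_j|<R$, we set
$$F(z_1,\dots,z_k)=\sum_{\gen(x)\leq g}\ \prod_{j=1}^kG_{z_j}(x_j).$$
The coefficients of this power series are the probabilities that the walks have genus at most $g$. For $\lambda\in(0,+\infty)^k$, define
$$W(\lambda)=\sum_{T\in\T}\ \prod_{\{h,\bar h\}}\frac1{\lambda_{j(h)}+\lambda_{j(\bar h)}}.$$
The goal of this section is the following statement.

\begin{theorem}\label{thm:real}
With $r_j=R\exp(-\zeta_j/N)$, as $N\to\infty$,
$$F(r_1,\dots,r_k)\sim\beta^{\,2-2g-k}\,N^{E/2}\,W\big(\sqrt{\zeta_1},\dots,\sqrt{\zeta_k}\big).$$
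\end{theorem}

\subsection{The two ends of an edge}
Consider the Martin kernel
$$\mathcal K_r(s,x)=\frac{G_r(s,x)}{G_r(x)}=G_r(s)\,\theta_r(s,x).$$
By Lemma~\ref{lem:naim}, it is continuous in $(r,x)\in[1,R]\times\overline\Gamma$. Say that a finite measure $\nu$ on $\partial\Gamma$ is \emph{conformal} if $s_*\nu=\mathcal K_R(s,\cdot)^2\,\nu$ for all $s\in\Gamma$. The proof of the next lemma is the shadow argument of Sullivan and Coornaert, see \cite{Coornaert}.

\begin{lemma}\label{lem:conformal}
Any two non-zero conformal measures are proportional.
\end{lemma}

\begin{proof}
Let $\nu\neq0$ be conformal and let $O(x)=\{\xi:(e|\xi)_x\leq L\}$. On this shadow, $\mathcal K_R(x,\cdot)$ is comparable to $1/G_R(x)$ by Theorem~\ref{thm:ancona}(1). Thus $\nu(O(x))$ is comparable to $G_R(x)^2\,\nu(x^{-1}O(x))$.

For large $L$, the complement of $x^{-1}O(x)$ has small visual diameter, uniformly in $x$. Since $\Gamma$ fixes no boundary point, $\nu$ is not carried by one point. So for large $L$, $\nu(O(x))$ is comparable to $G_R(x)^2$, uniformly in $x$.

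A visual ball is squeezed between the shadows of two points at bounded distance from each other. If $\nu'\neq0$ is also conformal, we deduce that $\nu'(B(\xi,5t))\leq C\nu(B(\xi,t))$ for all $\xi$ and $t$. The Vitali covering lemma gives $\nu'\leq C\nu$.

Let now $t$ be maximal such that $\nu-t\nu'\geq0$. This measure is conformal. If it were non-zero, it would dominate a positive multiple of $\nu'$, contradicting maximality.
\end{proof}

\begin{proposition}\label{prop:ends}
There exists a probability measure $\nu$ on $\partial\Gamma$ such that, as $r,r'\nearrow R$,
$$\frac1{I(r,r')}\sum_xG_r(x)G_{r'}(x)\,\delta_{(x,x^{-1})}\longrightarrow\nu\otimes\nu$$
weakly on $\overline\Gamma^{\,2}$.
\end{proposition}

\begin{proof}
Let $m$ be a limit point. Since $I(r,r')\to\infty$, it is carried by $(\partial\Gamma)^2$. Let $f_1,f_2\geq0$ be continuous on $\overline\Gamma$ and let $s\in\Gamma$. Substituting $y=sx$ gives
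$$\sum_xG_r(x)G_{r'}(x)f_1(sx)f_2(x^{-1})=\sum_yG_r(y)G_{r'}(y)\,\mathcal K_r(s,y)\mathcal K_{r'}(s,y)f_1(y)f_2(y^{-1}s).$$
Moreover, $f_2(y^{-1}s)-f_2(y^{-1})$ tends to $0$ as $|y|\to\infty$. In the limit, we see that the measure $f_1\mapsto\int f_1\otimes f_2\,dm$ is conformal for every $f_2$.

By Lemma~\ref{lem:conformal}, $m$ is a product whose first factor is the unique conformal probability measure $\nu$. Since $\mu$ is symmetric, $m$ is invariant under the exchange of coordinates. Hence $m=\nu\otimes\nu$.
\end{proof}

\subsection{The weight of a vertex}
Set
$$\kappa=\int_{(\partial\Gamma)^3}\varphi(\xi_1,\xi_2,\xi_3)\,\theta_R(\xi_1,\xi_2)\,\theta_R(\xi_2,\xi_3)\,\theta_R(\xi_3,\xi_1)\,d\nu^{\otimes3}.$$
A relation of the form $J\sim\kappa I^3$ is at the heart of the proof of \eqref{eq:LLT} in \cite{GL,Gouezel}. Here we use it in the opposite direction, to evaluate $\kappa$.

\begin{lemma}\label{lem:kappa}
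We have $\kappa=\beta^{-2}$.
\end{lemma}

\begin{proof}
The group acts freely on $\Gamma^3$. By \eqref{eq:unity},
\begin{align*}
J(r)&=\sum_{x,y,z}\varphi(x,y,z)\,G_r(x,y)G_r(y,z)G_r(z,x)\\
&=\sum_{x,y,z}\varphi(x,y,z)\,\theta_r(x,y)\theta_r(y,z)\theta_r(z,x)\;G_r(x)^2G_r(y)^2G_r(z)^2.
\end{align*}
By Lemma~\ref{lem:naim} and Proposition~\ref{prop:ends}, $J(r)/I(r,r)^3$ tends to $\kappa$. By \eqref{eq:IJ}, it tends to $(\beta/8)/(\beta/2)^3=\beta^{-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}
Consider the sum
$$\Sigma_N=\sum_{T\in\T}\ \sum_{a\text{ long}}\Phi(a)\,\GG(w(a))=\sum_xM_N(x)\,\GG(x).$$

\emph{Step 1. Comparison of $F$ with $\Sigma_N$.}
By Theorem~\ref{thm:ancona}(1), we have $\GG(w(a))\leq CH(a)$ for the labellings given by Proposition~\ref{prop:wicks}. By Lemma~\ref{lem:chain}, the same holds for all long $D$-taut labellings.

A tuple of genus at most $g$ outside $\mathcal G_N$ comes from a non-generic labelling in Proposition~\ref{prop:wicks}. Likewise, the terms of $\Sigma_N$ with $w(a)\notin\mathcal G_N$ come from non-generic labellings. By Lemma~\ref{lem:generic},
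$$F(r_1,\dots,r_k)=\sum_{x\in\mathcal G_N}\GG(x)+o(N^{E/2}),\qquad
\Sigma_N=\sum_{x\in\mathcal G_N}M_N(x)\GG(x)+o(N^{E/2}).$$
Since $\Sigma_N=O(N^{E/2})$, Corollary~\ref{cor:mult} shows that $F(r_1,\dots,r_k)=\Sigma_N+o(N^{E/2})$.

\emph{Step 2. Asymptotics of $\Sigma_N$.}
Apply \eqref{eq:factor} to each face. For long labellings, we get uniformly
$$\Phi(a)\,\GG(w(a))=(1+o(1))\,H(a)\prod_v\Theta_v(a).$$
Here $\Theta_v(a)$ is the product of $\varphi(a(h_1),a(h_2),a(h_3))$ and of three Na\"im kernels, one for each corner at $v$. Each kernel is taken at the parameter $r_j$ of the face containing that corner. By Lemma~\ref{lem:naim}, $\Theta_v$ is a continuous function on $\overline\Gamma^{\,3}$, which converges uniformly to the integrand defining $\kappa$.

By Proposition~\ref{prop:ends}, under $H/Z_T$ the labels of the $2E$ oriented edges converge in law to independent points of law $\nu$. Distinct vertices have distinct outgoing edges, and labellings are long with probability tending to $1$. Therefore
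$$\Sigma_N\sim\kappa^V\sum_{T\in\T}Z_T.$$
We conclude by \eqref{eq:ZT}, \eqref{eq:IJ} and Lemma~\ref{lem:kappa}, since $E-2V=2-2g-k$. \qed

\section{The Green function at complex parameters}\label{sec:complex}

For $|z|<R$, we write $\lambda(z)=|1-z/R|^{1/2}$.

\begin{proposition}\label{prop:complex}
There exists $c>0$ such that, for all $x\in\Gamma$ and $|z|<R$,
$$|G_z(x)|\leq G_R(x)\exp\big(-c\lambda(z)|x|\big).$$
\end{proposition}

\begin{proof}
For a finite path $\omega$, let $\mu(\omega)$ be the product of the probabilities of its steps. For a finite set $Y\subset\Gamma$, set
$$m_n(Y)=\frac{R^n}n\sum_l\mu(l),$$
where $l$ runs over the closed paths of length $n$, with arbitrary starting point, which meet $Y$. Sorting paths according to their loop erasure gives the classical identity
\begin{equation}\label{eq:erasure}
G_z(x)=\sum_\omega z^{|\omega|}\mu(\omega)\exp\Big(\sum_{n\geq1}m_n(\omega)(z/R)^n\Big),
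\end{equation}
where $\omega$ runs over the self-avoiding paths from $e$ to $x$, see \cite[Chapter~9]{LL}. This is an identity of power series with non-negative coefficients, so it holds for $|z|\leq R$.

We claim that there exists $n_0$ such that, for every such $\omega$ and every $n\geq n_0$,
\begin{equation}\label{eq:loops}
m_n(\omega)\geq c\,|x|\,n^{-3/2}.
\end{equation}
Let $Y\subset\omega$ consist of one point of each length $0,1,\dots,|x|$. By \eqref{eq:decay}, the sum $\sum_{y'\in Y}G_R(y,y')$ is bounded uniformly in $y\in Y$. Let $N_Y(l)$ be the number of times in $\{0,\dots,n-1\}$ at which $l$ is in $Y$. Rotating the closed paths, we get
$$m_n(\omega)\geq m_n(Y)=R^n\sum_{y\in Y}\ \sum_{l\text{ starting at }y}\frac{\mu(l)}{N_Y(l)}.$$
For fixed $y$, the paths $l$ starting at $y$ satisfy $R^n\sum_l\mu(l)\geq cn^{-3/2}$ for large $n$, by \eqref{eq:LLT}. On the other hand, \eqref{eq:uniform} gives
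\begin{align*}
R^n\sum_l\mu(l)N_Y(l)&=R^n\sum_{y'\in Y}\sum_{i=0}^{n-1}p_i(y^{-1}y')\,p_{n-i}(y^{-1}y')\\
&\leq Cn^{-3/2}\sum_{y'\in Y}G_R(y,y')\leq Cn^{-3/2}.
\end{align*}
The Cauchy--Schwarz inequality now yields \eqref{eq:loops}.

Next, for $|s|\leq1$,
\begin{equation}\label{eq:sqrt}
\sum_{n\geq n_0}n^{-3/2}(1-\re s^n)\geq c\,|1-s|^{1/2}.
\end{equation}
Indeed, write $1-\sqrt{1-s}=\sum_{n\geq1}\alpha_ns^n$, where $\alpha_n$ is comparable to $n^{-3/2}$. Then
$$\sum_{n\geq1}\alpha_n(1-\re s^n)=\re\sqrt{1-s}\geq(|1-s|/2)^{1/2}.$$
The terms with $n<n_0$ are $O(|1-s|)$, which proves \eqref{eq:sqrt} near $s=1$. Away from $1$, its left-hand side is continuous and positive.

By \eqref{eq:loops} and \eqref{eq:sqrt}, the modulus of each term of \eqref{eq:erasure} is at most $\exp(-c\lambda(z)|x|)$ times its value at $z=R$.
\end{proof}

\begin{corollary}\label{cor:derivative}
For all $x\in\Gamma$ and $|z|<R$,
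$$\Big|\frac{d}{dz}\big(zG_z(x)\big)\Big|\leq C\lambda(z)^{-2}\,G_R(x)\exp\big(-c\lambda(z)|x|\big).$$
\end{corollary}

\begin{proof}
Write $\lambda=\lambda(z)\leq\sqrt2$. The derivative equals $\sum_yG_z(e,y)G_z(y,x)$. Let $q$ be a point of $[e,x]$ closest to $y$. By Theorem~\ref{thm:ancona}(1),
$$G_R(e,y)G_R(y,x)\leq CG_R(x)G_R(q,y)^2.$$
Moreover, $|y|+d(y,x)\geq(|x|+d(q,y))/2$. We apply Proposition~\ref{prop:complex} to both factors, sum over $y$ with Theorem~\ref{thm:ancona}(2), and then sum over $q$. This gives the bound $C(1+|x|)\lambda^{-1}G_R(x)\exp(-c\lambda|x|)$. Halving $c$, we can replace $1+|x|$ by $C/\lambda$.
\end{proof}

\begin{corollary}\label{cor:majorant}
Let $\widetilde F=\partial_{z_1}\cdots\partial_{z_k}(z_1\cdots z_kF)$ and $\lambda_j=\lambda(z_j)$. Then
$$|\widetilde F(z_1,\dots,z_k)|\leq C\,(\lambda_1\cdots\lambda_k)^{-2}\,W(\lambda_1,\dots,\lambda_k).$$
\end{corollary}

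\begin{proof}
Apply Corollary~\ref{cor:derivative} to each $x_j$, and write $x=w(a)$ as in Proposition~\ref{prop:wicks}. Straightness and Theorem~\ref{thm:ancona}(1) give
$$|\widetilde F(z)|\leq\frac{C}{(\lambda_1\cdots\lambda_k)^2}\sum_{T\in\T}\ \prod_{\{h,\bar h\}}\ \sum_{y\in\Gamma}G_R(y)^2\exp\big(-c(\lambda_{j(h)}+\lambda_{j(\bar h)})|y|\big).$$
By Theorem~\ref{thm:ancona}(2), each inner sum is at most $C/(\lambda_{j(h)}+\lambda_{j(\bar h)})$.
\end{proof}

\section{Proof of the local limit theorem}\label{sec:proof}

\subsection{The limiting Laplace transform}
Set
$$f(t)=2^{g-1}\pi^{-k/2}\sqrt{t_1\cdots t_k}\;P_{g,k}(t).$$
This function is homogeneous of degree $3g-3+3k/2=E/2-k$.

\begin{lemma}\label{lem:laplace}
For $\zeta\in(0,+\infty)^k$,
$$W\big(\sqrt{\zeta_1},\dots,\sqrt{\zeta_k}\big)=\int_{(0,+\infty)^k}f(t)\exp(-\zeta\cdot t)\,dt.$$
\end{lemma}

\begin{proof}
Write $\lambda_j=\sqrt{\zeta_j}$ and assume first that $2g-2+k>0$. Let $U$ run over the connected trivalent ribbon graphs of genus $g$ with $k$ numbered faces and no leaves. Kontsevich's identity \cite[Section~3]{Kontsevich} reads
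$$\sum_U\frac1{|\Aut U|}\prod_{\{h,\bar h\}}\frac1{\lambda_{j(h)}+\lambda_{j(\bar h)}}
=2^{\,2-2g-k}\sum_{d}\langle\tau_{d_1}\cdots\tau_{d_k}\rangle_g\prod_{j=1}^k\frac{(2d_j-1)!!}{\lambda_j^{2d_j+1}}.$$

The elements of $\T$ are obtained from the graphs $U$ by attaching, successively in each face, a pendant edge at the middle of a side. They have no automorphisms. Attaching it in the face $j$, on an edge whose other side is in the face $i$, multiplies the weight by $1/(2\lambda_j(\lambda_i+\lambda_j))$. Summing over the sides of the face $j$ amounts to applying the operator $-(2\lambda_j)^{-1}\partial_{\lambda_j}=-\partial_{\zeta_j}$.

Hence $W$ is obtained from Kontsevich's sum by applying all the operators $-\partial_{\zeta_j}$. It remains to note that $\sum d_j=3g-3+k$ and that
$$-\frac{d}{d\zeta}\,\frac{(2d-1)!!}{\zeta^{d+1/2}}=\frac{2^d}{\sqrt\pi}\int_0^\infty t^{d+1/2}\exp(-\zeta t)\,dt.$$

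If $(g,k)=(0,2)$, the only graph is a circle with one pendant edge on each side. Thus
$$W=\frac1{4\lambda_1\lambda_2(\lambda_1+\lambda_2)^2}=\int_0^\infty s\,\frac{\exp(-s\lambda_1)}{2\lambda_1}\,\frac{\exp(-s\lambda_2)}{2\lambda_2}\,ds.$$
The function $\exp(-s\sqrt\zeta)/(2\sqrt\zeta)$ is the Laplace transform of $\exp(-s^2/4t)/\sqrt{4\pi t}$. Integrating in $s$, we find that $W$ is the transform of $\sqrt{t_1t_2}/(2\pi(t_1+t_2))$, which is $f(t)$.
\end{proof}

The coefficients of $P_{g,k}$ are non-negative in the stable case and $W>0$. Hence $f$ is positive on $(0,+\infty)^k$.

\subsection{Fourier inversion}
For $n=(n_1,\dots,n_k)$, set
$$u(n)=R^{n_1+\dots+n_k}\,\Pp\big(\gen(X^1_{n_1},\dots,X^k_{n_k})\leq g\big).$$
On the domain $\{\re\zeta_j>0\text{ for all }j\}$, consider the holomorphic functions
$$A_N(\zeta)=N^{-E/2}\sum_nu(n)\exp(-\zeta\cdot n/N).$$
By Theorem~\ref{thm:real} and Lemma~\ref{lem:laplace}, they converge at real points to the Laplace transform of $\beta^{2-2g-k}f$. They are locally bounded because $u\geq0$. By Vitali's theorem, they converge locally uniformly, together with their derivatives. Therefore
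$$\widetilde A_N(\zeta):=\prod_j\big(N^{-1}-\partial_{\zeta_j}\big)A_N(\zeta)=N^{-E/2-k}\sum_nu(n)\prod_j(n_j+1)\,\exp(-\zeta\cdot n/N)$$
converges to the Laplace transform $\widetilde A$ of $\beta^{2-2g-k}\,t_1\cdots t_kf(t)$.

We have $\widetilde A_N(\zeta)=N^{-E/2-k}\widetilde F(z)$ with $z_j=R\exp(-\zeta_j/N)$. Take $\zeta_j=1+\mathrm i\,y_j$ with $|y_j|\leq\pi N$. Then $\lambda(z_j)^2$ is comparable to $(1+|y_j|)/N$. In each term of $W$, the pendant edge of the face $j$ contributes $1/(2\lambda(z_j))$, and every other edge contributes at most $C\sqrt N$. Corollary~\ref{cor:majorant} thus gives the integrable bound
\begin{equation}\label{eq:dominated}
|\widetilde A_N(1+\mathrm i\,y_1,\dots,1+\mathrm i\,y_k)|\leq C\prod_j(1+|y_j|)^{-3/2}.
\end{equation}

Cauchy's formula reads
$$N^{-E/2}\,u(n)\prod_j(n_j+1)=\frac1{(2\pi)^k}\int_{[-\pi N,\pi N]^k}\widetilde A_N(\zeta)\exp(\zeta\cdot n/N)\,dy.$$
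Assume that $n/N$ converges to $t\in(0,+\infty)^k$. By \eqref{eq:dominated} and dominated convergence, the right-hand side converges to the inverse Laplace transform of $\widetilde A$ at $t$, that is, to $\beta^{2-2g-k}\,t_1\cdots t_kf(t)$. By homogeneity of $f$,
$$u(n)\sim\beta^{\,2-2g-k}f(n).$$
Taking $N=n_1$ and arguing along subsequences, we see that this holds whenever the $n_j$ tend to infinity with bounded ratios.

For $g\geq1$, the same estimate for $g-1$ shows that the tuples of genus less than $g$ only contribute $O(n_1^{-3})\,u(n)$. When $(g,k)=(1,1)$, we use \eqref{eq:LLT} for this last step. This proves Theorem~\ref{thm:main}, hence Theorem~\ref{thm:one}.

Corollary~\ref{cor:universal} follows from the cases $(g,k)=(1,1)$ and $(0,2)$, since $Y_n$ and $Y_n^{-1}$ have the same law. \qed

\begin{remark}
The absence of torsion is used only through \eqref{eq:centralizer}, in Lemma~\ref{lem:generic}. We make no claim for groups with torsion, for non-symmetric walks, or for a genus which grows with $n$.
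\end{remark}

\end{document}
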